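\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
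\DeclareMathOperator{\Spec}{Spec}

\title{Character degrees of algebraic groups over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the shape of the irreducible character degrees of $G(\F_q)$ for an arbitrary linear algebraic group $G$, in every characteristic. Each degree is a product of cyclotomic values, a power of $q^{1/2}$, and one of boundedly many constants. We also prove that the number of characters of $G(\F_{q^n})$ of each kind obeys a Lefschetz formula in $n$. The proof combines block theory at large primes with point counts on the representation varieties of surfaces of unbounded genus. It follows that the number of character degrees is bounded in any algebraic family of groups, and that the $E$-polynomials of these varieties satisfy a linear recurrence in the genus.
\end{abstract}

\maketitle
\tableofcontents

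\section{Introduction}

The character degrees of a finite reductive group are the values at $q$ of finitely many polynomials, each of which divides the order of the group. This was proved by Green \cite{Gre55} for $\GL_n$ and by Lusztig \cite{Lus84,Lus88} in general, in both cases as a result of classifying the irreducible characters. For other algebraic groups, such as parabolic subgroups or groups over finite local rings, no classification is available. The aim of this paper is to prove the corresponding uniformity statement for all linear algebraic groups.

Let $G$ be a linear algebraic group over a finite field $\F_q$ of characteristic $p$. We do not assume that $G$ is connected. We say that $G$ has \emph{complexity at most $d$} if it can be embedded in $\GL_d$ as the zero set of polynomials of degree at most $d$. Let $\Phi_e$ be the $e$th cyclotomic polynomial, and let $P_G\in\Z[x]$ be the order polynomial of the identity component $G^\circ$, so that $|G^\circ(\F_q)|=P_G(q)$; see \S\ref{ssec:groups}.

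\subsection{The main theorems}

Our first theorem describes the degrees.

\begin{thm}[Theorem~\ref{thm:degrees}]\label{thm:intro-degrees}
For every $d\ge1$ there are integers $B$ and $p_0$ with the following property. Let $G$ be a linear algebraic group of complexity at most $d$ over any finite field $\F_q$, and let $\chi$ be an irreducible complex character of $G(\F_q)$.
\begin{enumerate}
\item There is a polynomial
\begin{equation}\label{eq:shape}
f(x)=\kappa\,x^a\prod_e\Phi_e(x)^{2r_e},\qquad \kappa\in\{1,\dots,B\},\quad a,r_e\in\Z_{\ge0},
\end{equation}
dividing $P_G^2$ in $\Q[x]$, such that
\[
\chi(1)=\frac{|G(\F_q)|}{\sqrt{f(q)}}.
\]
\item If $p>p_0$, then $f$ can be chosen to be a square in $\Z[x]$.
\end{enumerate}
\end{thm}

Our second theorem counts the characters. We say that a function $\Z_{\ge1}\to\Q$ is of \emph{Lefschetz type} if it is a rational linear combination of functions $n\mapsto\alpha^n$, where the $\alpha$ are Weil $q$-integers.

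\begin{thm}[Theorem~\ref{thm:multiplicities}]\label{thm:intro-mult}
Let $G$ be a linear algebraic group over $\F_q$. There are polynomials $f_1,\dots,f_k$ of the form \eqref{eq:shape} and functions $N_1,\dots,N_k\colon\Z_{\ge1}\to\Z_{\ge0}$ of Lefschetz type such that, for all $n\ge1$ and $s\in\CC$,
\[
\sum_{\chi\in\Irr G(\F_{q^n})}\chi(1)^{-s}=\sum_{i=1}^kN_i(n)\left(\frac{|G(\F_{q^n})|}{\sqrt{f_i(q^n)}}\right)^{-s}.
\]
\end{thm}

\begin{example}
The constant $\kappa$ is needed already for $\SL_2$ with $q$ odd, where the characters of degree $(q\pm1)/2$ have $\kappa=4$. Odd exponents $a$ are needed for the fake Heisenberg groups of \cite{BD06}. For instance, let $G$ be the group of matrices
\[
\begin{pmatrix}1&t&z\\0&1&t^p\\0&0&1\end{pmatrix}.
\]
If $q$ is an odd power of $p$, then the characters which are nontrivial on the subgroup $t=0$ have degree $\sqrt{q/p}$, so $f=px^3$.
\end{example}

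\begin{remark}
The $N_i$ cannot in general be polynomials in $q^n$, by the examples of Halasi--P\'alfy \cite{HP11}. Polynomiality was conjectured for unitriangular groups by Lehrer \cite{Leh74}, and for automorphism groups of finite modules by Onn \cite{Onn08}. Our results do not decide those conjectures.
\end{remark}

We record three consequences. Let $\pi_g$ be the fundamental group of a closed orientable surface of genus $g$, and let $E(X;u,v)$ be the Hodge--Deligne polynomial of a complex variety $X$.

\begin{cor}[\S\ref{ssec:applications}]\label{cor:intro}\leavevmode
\begin{enumerate}
\item The number of distinct character degrees of $G(\F_q)$ is bounded in terms of the complexity of $G$.
\item Let $\mathfrak o$ be a complete discrete valuation ring with uniformizer $\varpi$ and residue field $\F_q$, and let $\mathfrak o_n$ be its unramified extension of degree $n$. For every affine group scheme $\cG$ of finite type over $\mathfrak o/\varpi^r$, the conclusion of Theorem~\ref{thm:intro-mult} holds for the groups $\cG(\mathfrak o_n/\varpi^r)$.
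\item Let $H$ be a complex linear algebraic group. There are polynomials $f_1,\dots,f_k$ of the form \eqref{eq:shape}, all squares in $\Z[x]$, and $e_1,\dots,e_k\in\Q(u,v)$ such that
\[
E(\Hom(\pi_g,H);u,v)=\sum_{i=1}^ke_i(u,v)\,f_i(uv)^g\qquad\text{for all }g\ge0.
\]
\end{enumerate}
\end{cor}

\subsection{Related work}

For connected reductive groups, Lusztig's results are more precise than Theorem~\ref{thm:intro-degrees}: they identify the polynomials, and they show that $f$ is a square for every $p$. Our proof does not use them.

For unipotent groups of nilpotence class less than $p$, the degrees can be read off from the orbit method \cite{Kaz77,BD06}. Isaacs \cite{Isa95} proved that the degrees of algebra groups are powers of $q$, and Boyarchenko \cite{Boy10} proved the same for unipotent groups with connected centralizers. Following a proposal of Lusztig \cite{Lus06}, the characters of unipotent groups were related to character sheaves by Boyarchenko--Drinfeld \cite{BD06} and Boyarchenko \cite{Boy13}, and those of groups with solvable identity component by Deshpande \cite{Des17}. Half-integral powers of $q$ appear in that theory as functional dimensions.

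The closest earlier result for general groups is due to Hadas \cite{Had22}. He proved that for a fixed group scheme, the number of character degrees is bounded over all finite fields of \emph{sufficiently large characteristic}. Corollary~\ref{cor:intro}(1) removes this hypothesis. This matters when $G$ is given over $\F_q$, since one is then not free to enlarge $p$. To our knowledge, neither of the main theorems was previously known for general $G$.

Frobenius's formula for $|\Hom(\pi_g,\Gamma)|$ has often been used to move information between character degrees and representation varieties; see \cite{LS05,HRV08,AA16,Had22}. Formulas as in Corollary~\ref{cor:intro}(3) have been computed for particular groups, for instance for small groups of triangular matrices by Hablicsek--Vogel \cite{HV22}.

\subsection{Discussion of the proofs}

Put $\lambda(\chi)=(|G(\F_q)|/\chi(1))^2$. By Frobenius's formula, the moments of $\lambda$ for the Plancherel measure count points on algebraic varieties. This alone cannot bound the number of values of $\lambda$, since traces of Frobenius in a family of elliptic curves have the same property. We need two further ingredients.
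\begin{enumerate}
\item At a large prime $\ell$ dividing $\Phi_e(q)$, the $\ell$-part of $\lambda(\chi)$ is a power of the $\ell$-part of $\Phi_e(q)$, and \emph{the exponent does not depend on $\ell$}. We prove this with Brauer's theory of blocks. For reductive groups it is part of the generic block theory of Brou\'e--Malle--Michel \cite{BMM93}.
\item The number of Frobenius eigenvalues of the genus $g$ representation variety grows at most exponentially in $g$, by a theorem of Bombieri \cite{Bom78}. Their multiplicities are \emph{integers}.
\end{enumerate}

The first ingredient gives no information at small primes or at $p$. We therefore replace $\F_q$ by $\F_{q^m}$, where $m$ is large and has no small prime factors. The small primes other than $p$ then contribute a bounded amount, and only the power of $p$ is unknown. Now suppose that some characters violate the theorem. After rescaling, their values of $\lambda$ have a limiting distribution as $m\to\infty$. By (2) this distribution has bounded support and integral moments, and by (1) its support consists of rational numbers accumulating only at $0$. It must then be supported on the integers, and this gives a contradiction.

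Base change of large degree, used to supply tori with elements of large prime order which behave like generic elements, is a technique of Cotner--Feng \cite[\S 9.4]{CF26} for $p$-adic groups. Descent by congruences along extensions of prime degree, which we use in Theorem~\ref{thm:multiplicities}, appears there and in the work of Geck \cite{Gec20} and Cotner \cite{Cot26}. The integrality arguments in Lemmas~\ref{lem:division} and~\ref{lem:measure} are of a classical kind, going back to Fatou and Pisot.

\subsection{Outline of the paper}

In \S\ref{sec:notation} we fix notation. In \S\ref{sec:lefschetz} we prove some general facts about functions of Lefschetz type, and in \S\ref{sec:moments} we apply them to the moments of $\lambda$. The block theory is in \S\ref{sec:blocks}, which can be read independently of the two sections before it. In \S\ref{sec:degrees} we put these together and prove Theorem~\ref{thm:intro-degrees}. In \S\ref{sec:mult} we deduce Theorem~\ref{thm:intro-mult} and Corollary~\ref{cor:intro}.

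\section{Notation and conventions}\label{sec:notation}

\subsection{Finite groups}

For a finite group $\Gamma$ and $\chi\in\Irr\Gamma$, we put
\[
c(\chi)=|\Gamma|/\chi(1),\qquad\lambda(\chi)=c(\chi)^2.
\]
Thus $c(\chi)$ is a positive integer dividing $|\Gamma|$. For a prime $\ell$, we write $v_\ell$ for the $\ell$-adic valuation, $n_\ell$ for the $\ell$-part of an integer $n$, and $\gamma_\ell$ for the $\ell$-part of $\gamma\in\Gamma$. The \emph{section} of an $\ell$-element $u$ is the set of $\gamma\in\Gamma$ such that $\gamma_\ell$ is conjugate to $u$.

\subsection{Algebraic groups}\label{ssec:groups}

Linear algebraic groups are smooth. If $G$ has complexity at most $d$, then we fix an embedding $G\subset\GL_d$ over $\F_q$ such that $G(\ol\F_q)$ is the zero set in $\GL_d(\ol\F_q)$ of polynomials over $\F_q$ of degree at most $d$ in the matrix entries. By linear algebra, the number of polynomials needed is bounded in terms of $d$. Extension of the ground field does not increase the complexity. We put $\Gamma_n=G(\F_{q^n})$.

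By \cite[11.16]{Ste68}, applied to the reductive quotient of $G^\circ$, there are integers $N,d_i$ and roots of unity $\epsilon_i$ such that $|G^\circ(\F_{q^n})|=q^{Nn}\prod_i(q^{d_in}-\epsilon_i^n)$. We set $P_G(x)=x^N\prod_i(x^{d_i}-\epsilon_i)$. Lang's theorem gives $|\Gamma_n|=|\pi_0(G)(\F_{q^n})|\cdot|G^\circ(\F_{q^n})|$.

\subsection{Functions of Lefschetz type}

We regard $\ol\Q$ as a subfield of $\CC$. A \emph{Weil $q$-number} is an algebraic number all of whose conjugates have absolute value $q^{w/2}$ for one $w\in\Z$. It is a \emph{Weil $q$-integer} if it is also an algebraic integer.

Let $A(n)=\sum_\alpha m_\alpha\alpha^n$ be of Lefschetz type, with the $\alpha$ distinct. The $m_\alpha$ are determined by the values of $A$ at large $n$. Since these values are rational, $m_\alpha$ is constant on Galois orbits. We put $\|A\|=\sum_\alpha|m_\alpha|$, and we call $A$ \emph{integral} if all $m_\alpha$ lie in $\Z$. By the trace formula and \cite[\S 3.3]{Del80}, the function $n\mapsto|X(\F_{q^n})|$ is integral of Lefschetz type for every variety $X$ over $\F_q$.

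\subsection{Progressions}

A \emph{progression} is a set $\cM=m_0+M\Z_{\ge0}$ with $m_0,M\ge1$. The \emph{mean} of a function on $\cM$ is the limit of its averages over initial segments. A function $A$ has \emph{growth rate} $\rho$ on $\cM$ if
\[
0<\limsup_{m\in\cM}|A(m)|\rho^{-m}<\infty.
\]
A nonnegative function is \emph{regular} on $\cM$ if it vanishes identically on $\cM$, or has growth rate $q^k$ for some $k\in\Z$.

\section{Generalities on functions of Lefschetz type}\label{sec:lefschetz}

This section contains no group theory. We study the leading term of a nonnegative function of Lefschetz type on a progression, prove a division lemma, and show that sums of squares of point counts are regular.

\subsection{Leading terms}

\begin{lemma}\label{lem:power-sum}
Let $A(m)=\sum_\alpha m_\alpha\alpha^m$ be a finite sum with $\alpha\in\CC^\times$ and $m_\alpha\in\CC$. Suppose that $A$ is not identically zero on a progression $\cM$. Then there is a number $\rho$ among the $|\alpha|$ such that the terms with $|\alpha|>\rho$ add up to zero on $\cM$, and $|A(m)|^2\rho^{-2m}$ has positive mean on $\cM$. In particular, $A$ has growth rate $\rho$ on $\cM$.
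\end{lemma}

\begin{proof}
Collect terms according to the value of $\beta=\alpha^M$, and write $A(m_0+Mj)=\sum_\beta b_\beta\beta^j$. Some $b_\beta$ is nonzero. Let $\rho^M$ be the largest $|\beta|$ for which this is so. The mean in question is $\rho^{-2m_0}\sum_{|\beta|=\rho^M}|b_\beta|^2$.
\end{proof}

Thus if such a sum vanishes at all large $m\in\cM$, then it vanishes on all of $\cM$. This is what will let us return from $\F_{q^m}$ to $\F_q$.

\begin{lemma}\label{lem:leading}
Let $A$ be integral of Lefschetz type, and let $\cM=1+M\Z_{\ge0}$. Suppose that $A$ is nonnegative on $\cM$, with growth rate $q^k$ for some $k\in\Z$.
\begin{enumerate}
\item We have $A(m)\le\|A\|q^{mk}$ for all $m\in\cM$.
\item The mean of $A(m)q^{-mk}$ on $\cM$ is a positive integer.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:power-sum}, we may discard the terms with $|\alpha|>q^k$. This proves (1). For $|z|\le1$, the mean of $z^m$ on $\cM$ is $z$ if $z^M=1$ and is $0$ otherwise. So the mean in (2) equals
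\[
\sum_{\zeta^M=1}m_{\zeta q^k}\,\zeta.
\]
This is a Galois-invariant algebraic integer, so it lies in $\Z$. Finally, $a_m=A(m)q^{-mk}$ satisfies $a_m^2\le\|A\|a_m$, and $a_m^2$ has positive mean by Lemma~\ref{lem:power-sum}. Hence $a_m$ has positive mean.
\end{proof}

\subsection{Division and congruences}

\begin{lemma}\label{lem:division}
Let $A$ be of Lefschetz type, and let $\Pi\in\Z[x]$ be nonzero. Suppose that $N(n)=A(n)/\Pi(q^n)$ is an integer for all large $n$. Then $N$ agrees for large $n$ with a function of Lefschetz type.
\end{lemma}

\begin{proof}
Expand $1/\Pi(x)$ as a Laurent series in $x^{-1}$, substitute $x=q^n$, and multiply by $A(n)$. Keep only the terms $\beta^n$ with $|\beta|\ge1$. This gives a finite sum $S(n)=\sum_\beta m_\beta\beta^n$ such that $N(n)-S(n)\to0$. Here the $\beta$ are distinct Weil $q$-numbers, and the $m_\beta$ are nonzero rational numbers, constant on Galois orbits.

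Let $\Psi$ be a squarefree polynomial over $\Z$ whose roots are the $\beta$, and let $\tau$ be the shift operator on sequences. Then $\Psi(\tau)S=0$. So $\Psi(\tau)N$ is eventually a sequence of integers tending to $0$, and hence is eventually zero. Therefore $N-S$ is eventually a linear combination of the $\beta^n$. It tends to $0$ and all $|\beta|\ge1$, so it is eventually zero by Lemma~\ref{lem:power-sum}.

It remains to see that each $\beta$ is integral. Applying $\prod_{\beta'\ne\beta}(\tau-\beta')$ to $N$ shows that a fixed nonzero multiple of $\beta^n$ is an algebraic integer for all large $n$. So $\beta$ is an algebraic integer.
\end{proof}

\begin{lemma}\label{lem:congruence}
If $A$ is of Lefschetz type, then $A(n\ell)\equiv A(n)\pmod\ell$ for all $n$ and all large primes $\ell$.
\end{lemma}

\begin{proof}
We may assume that $A(n)=\sum\alpha^n$, where $\alpha$ runs over one Galois orbit of algebraic integers. Then $A(n\ell)\equiv A(n)^\ell\equiv A(n)$.
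\end{proof}

\subsection{Sums of squares}

Let $X$ be a variety over $\F_q$. A \emph{counting function} on $X$ is a family of functions $t_m\colon X(\F_{q^m})\to\Z$ which is a $\Z$-linear combination of families $x\mapsto|Y_x(\F_{q^m})|$, for morphisms of varieties $Y\to X$.

\begin{prop}\label{prop:squares}
If $t$ is a counting function on $X$, then $S(m)=\sum_{x\in X(\F_{q^m})}t_m(x)^2$ is regular on every progression.
\end{prop}

\begin{proof}
A finite sum of regular functions is regular, so we may stratify $X$. We may also divide the progression into finitely many smaller ones.

Choose a prime $\ell\ne p$ and an isomorphism $\ol\Q_\ell\cong\CC$. By \cite[3.3.1]{Del80}, $t$ is the trace function of a $\Z$-linear combination of mixed $\ol\Q_\ell$-sheaves. After stratifying, $X$ is smooth and these sheaves are lisse. Their irreducible constituents are then pure of integral weight.

Recall from Clifford theory that an irreducible lisse sheaf on a geometrically connected variety is induced from a geometrically irreducible sheaf over a finite extension of the ground field. So there is an integer $M'$ such that, over $\F_{q^{M'}}$, all connected components of $X$ are geometrically connected and all irreducible constituents of our sheaves are geometrically irreducible. We may assume that $m$ is constant modulo $M'$. Then $h=\gcd(m,M')$ is constant, and $m/h$ is prime to $M'/h$.

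Extend scalars to $\F_{q^h}$ and treat each connected component separately. If a component is not geometrically connected, then its field of constants has degree $r>1$ with $r\mid M'/h$. Such a component has no points over $\F_{q^m}$. We may therefore assume that $X$ is geometrically connected. In the same way, an irreducible constituent which is not geometrically irreducible is induced from an extension of degree $r>1$ with $r\mid M'/h$, and its trace function over $\F_{q^m}$ vanishes.

Two geometrically irreducible sheaves which are geometrically isomorphic differ by a constant twist. We can thus write
\[
t_m=\sum_jb_j(m)\,t_{\cL_j,m}.
\]
Here the $\cL_j$ are geometrically irreducible, pairwise geometrically non-isomorphic, and pure of weight $0$. Each $b_j(m)$ is a $\Z$-linear combination of functions $\alpha^m$ with $|\alpha|\in q^{\Z/2}$. Apply the trace formula and \cite[3.3.1]{Del80} to $\cL_i\otimes\cL_j^\vee$. By Schur's lemma, the Gram matrix of the functions $t_{\cL_j,m}$ is $q^{m\dim X}(I+o(1))$. Hence
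\[
S(m)=(1+o(1))\,q^{m\dim X}\sum_j|b_j(m)|^2.
\]
If every $b_j$ vanishes on the progression, then so does $S$. Otherwise, Lemma~\ref{lem:power-sum} shows that each nonzero $|b_j|^2$ has growth rate in $q^\Z$, and so does $S$.
\end{proof}

\section{Moments of the Plancherel measure}\label{sec:moments}

Throughout this section, $G$ has complexity at most $d$ over $\F_q$. For $Q\in\Z[x,T]$, define
\[
\av Q(n)=\sum_{\chi\in\Irr\Gamma_n}\frac{\chi(1)^2}{|\Gamma_n|}\,Q\bigl(q^n,\lambda(\chi)\bigr).
\]
We show that these functions satisfy the hypotheses of Lemma~\ref{lem:leading}, and we bound their norms.

\subsection{Representation varieties}

Frobenius's formula says that for a finite group $\Gamma$, an element $z\in\Gamma$, and $g\ge0$,
\begin{equation}\label{eq:frobenius}
\#\Bigl\{(x_i,y_i)\in\Gamma^{2g}:\prod_{i=1}^g[x_i,y_i]=z\Bigr\}=\frac1{|\Gamma|}\sum_{\chi\in\Irr\Gamma}\chi(1)\,\lambda(\chi)^g\,\chi(z).
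\end{equation}
Let $X_g=\Hom(\pi_g,G)$. Taking $z=1$ gives
\begin{equation}\label{eq:moment}
\av{T^g}(n)=|X_g(\F_{q^n})|.
\end{equation}

We will use the following bound.

\begin{thm}[{\cite[Theorem 1A]{Bom78}}]\label{thm:bombieri}
Let $X\subset\A^N_{\F_q}$ be defined by $r$ polynomials of degree at most $\delta$. Then the zeta function of $X$ has at most $(4\delta+9)^{N+r}$ zeros and poles, counted with multiplicity.
\end{thm}

\begin{lemma}\label{lem:norm}
There is an integer $B$, depending only on $d$, with the following property. For each $Q\in\Z[x,T]$ there is a constant $C_Q$ such that for all $g\ge0$, the function $\av{QT^g}$ is integral of Lefschetz type and
\[
\|\av{QT^g}\|\le C_QB^g.
\]
\end{lemma}

\begin{proof}
By linearity we may assume that $Q=1$, and we may take $g\ge1$. Present $X_g$ using the following variables: the matrices $x_i,y_i$, the inverses of their determinants, and auxiliary matrices $z_1,\dots,z_{g-1}$. The equations are those of $G$ for each $x_i$ and $y_i$, together with
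\[
z_iy_ix_i=z_{i-1}x_iy_i\qquad(1\le i\le g),
\]
where $z_0=z_g=1$. The degrees of these equations are bounded in terms of $d$. The numbers of variables and of equations are at most $g$ times a constant depending on $d$. Now apply \eqref{eq:moment} and Theorem~\ref{thm:bombieri}.
\end{proof}

From now on, $B$ denotes this integer.

\subsection{Regularity}

\begin{lemma}\label{lem:regular}
For every $P\in\Z[x,T]$ and $g\ge0$, the function $\av{P^2T^g}$ is regular on every progression.
\end{lemma}

\begin{proof}
Put $Q=PT^{\lfloor g/2\rfloor}$. It suffices to treat $\av{Q^2}$ and $\av{Q^2T}$. By \eqref{eq:frobenius},
\[
t_m(z)=\frac1{|\Gamma_m|}\sum_\chi\chi(1)\,Q(q^m,\lambda(\chi))\,\chi(z)
\]
is a counting function on $G$. It follows that
\[
t'_m(y,z)=\sum_{w\in\Gamma_m}t_m(ywzw^{-1})=\sum_\chi Q(q^m,\lambda(\chi))\,\chi(y)\chi(z)
\]
is a counting function on $G\times G$. The orthogonality relations give
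\[
\sum_zt_m(z)^2=\av{Q^2}(m),\qquad\sum_{y,z}t'_m(y,z)^2=|\Gamma_m|\cdot\av{Q^2T}(m).
\]
The ratio $|\Gamma_m|/q^{m\dim G}$ lies between two positive constants, so Proposition~\ref{prop:squares} finishes the proof.
\end{proof}

\section{Character degrees at large primes}\label{sec:blocks}

Throughout this section, $G$ has complexity at most $d$ over $\F_q$, and $\Gamma=G(\F_q)$. We compute $c(\chi)$ away from $p$ and the small primes. The main point is Lemma~\ref{lem:independence}, which compares the blocks of one character at two different primes.

\subsection{Hulls}

Let $Y\subset\Gamma$ be a set of commuting elements of order prime to $p$. Let $V_1,\dots,V_k$ be its joint eigenspaces in $\ol\F_q^{\,d}$, and let $T_Y\subset\GL_d$ be the torus of elements which act by a scalar on each $V_i$. This is the unit group of the algebra generated by $Y$, so it is defined over $\F_q$.

\begin{defn}
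The \emph{hull} of $Y$ is the group $Z_Y=(G\cap T_Y)_{\mathrm{red}}$.
\end{defn}

We have $Y\subset Z_Y(\F_q)$, and $Z_Y\subset Z_{Y'}$ whenever $Y\subset Y'$. An element of $\Gamma$ which centralizes (resp.\ normalizes) $Y$ also centralizes (resp.\ normalizes) $Z_Y$.

\begin{lemma}\label{lem:hull}
The number of geometric components of $Z_Y$ is at most a constant $L_0$ depending only on $d$. Moreover, there are integers $0\le r_e(Y)\le d$ such that
\[
|Z_Y^\circ(\F_q)|=\prod_{e=1}^d\Phi_e(q)^{r_e(Y)}.
\]
\end{lemma}

\begin{proof}
Over $\ol\F_q$, the equations of $G$ restrict to polynomials of degree at most $d$ in the coordinates $t_1,\dots,t_k$ of $T_Y$. Let $\Lambda\subset\Z^k$ be generated by the differences $\alpha-\beta$, where $t^\alpha$ and $t^\beta$ are monomials of degree at most $d$ which agree on $Z_Y$. Distinct characters of $Z_Y$ are linearly independent. So in each equation, the coefficients of the monomials having a given restriction to $Z_Y$ add up to zero. Every equation therefore vanishes on the common kernel of $\Lambda$, and this kernel has the same geometric points as $Z_Y$. Only finitely many pairs $(k,\Lambda)$ are possible for a given $d$, which proves the first claim.

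The Galois group acts on $X_*(T_Y)=\Z^k$ through a permutation $w$, and $X_*(Z_Y^\circ)$ is a $w$-stable sublattice. The order of $Z_Y^\circ(\F_q)$ is the value at $q$ of the characteristic polynomial of $w$ on this sublattice. This proves the second claim.
\end{proof}

We will call a prime $\ell$ \emph{large} in this section and in \S\ref{ssec:base-change} if $\ell\ne p$ and $\ell>\max(L_0,\,2d^2\cdot d!)$. A large prime divides $\Phi_e(q)$ for at most one $e\le d$, because $e$ must be the order of $q$ modulo $\ell$. If there is no such $e$, then $\ell\nmid|\GL_d(\F_q)|$. If there is, then Lemma~\ref{lem:hull} gives
\begin{equation}\label{eq:hull-order}
|Z_Y(\F_q)|_\ell=\Phi_e(q)_\ell^{\,r_e(Y)}.
\end{equation}

Let $\ell$ be large, and let $D\subset\Gamma$ be an $\ell$-subgroup. The irreducible representations of $D$ over $\ol\F_q$ have degree a power of $\ell$, and $\ell>d$. So $D$ is diagonalizable, and in particular abelian. Call $u\in D$ \emph{generic} if its eigenspaces are the joint eigenspaces of $D$. In that case $C_\Gamma(u)=C_\Gamma(D)$ and $Z_{\{u\}}=Z_D$.

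\begin{lemma}\label{lem:generic}
At least half of the elements of $D$ are generic. Each conjugacy class of $\Gamma$ meets $D$ in at most $d!$ elements, and $[N_\Gamma(D):C_\Gamma(D)]\le d!$.
\end{lemma}

\begin{proof}
The non-generic elements lie in at most $\binom d2$ proper subgroups, each of index at least $\ell$. A diagonal matrix is conjugate to at most $d!$ diagonal matrices. The last claim follows by applying the second to a generic element.
\end{proof}

\subsection{Recollections on blocks}\label{ssec:recollections}

Let $\chi\in\Irr\Gamma$ lie in an $\ell$-block $\mathfrak B$ with abelian defect group $D$. We use the following classical theorems of Brauer.
\begin{enumerate}
\item[(B1)] The integer $c(\chi)_\ell$ divides $|D|$, and $D$ is the largest normal $\ell$-subgroup of $N_\Gamma(D)$.
\item[(B2)] The blocks $\mathfrak b$ of $C_\Gamma(D)$ with $\mathfrak b^\Gamma=\mathfrak B$ form one orbit under $N_\Gamma(D)$.
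\item[(B3)] Let $u$ be an $\ell$-element. On the $\ell$-regular elements of $C_\Gamma(u)$, the function $y\mapsto\chi(uy)$ is a linear combination of irreducible Brauer characters from the blocks $\mathfrak b$ with $\mathfrak b^\Gamma=\mathfrak B$.
\item[(B4)] If $\chi(\gamma)\ne0$, then $\gamma_\ell$ lies in a conjugate of $D$.
\item[(B5)] If $u\in D$, then $\chi$ is not identically zero on the section of $u$.
\end{enumerate}
For (B1)--(B4), see \cite[Chapters 3--5 and 9]{Nav98}. Statement (B5) is the nonvanishing of irreducible characters on major subsections \cite[(4C)]{Bra68}; see also \cite[Chapter 1]{Sam14}. It applies because $u$ is central in $D$.

\subsection{Defect groups and heights}

The first equality below is a case of Brauer's height zero conjecture, proved for all abelian defect groups by Kessar--Malle \cite{KM13}. For large primes, Brauer's method of contributions \cite{Bra68} gives a short proof, which we include.

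\begin{lemma}\label{lem:defect}
Let $\ell$ be a large prime dividing $\Phi_e(q)$, where $e\le d$. Let $D$ be a defect group of the $\ell$-block of $\chi\in\Irr\Gamma$. Then $D$ is the Sylow $\ell$-subgroup of $Z_D(\F_q)$, and
\[
c(\chi)_\ell=|D|=\Phi_e(q)_\ell^{\,r_e(D)}.
\]
\end{lemma}

\begin{proof}
The Sylow $\ell$-subgroup of the abelian group $Z_D(\F_q)$ contains $D$ and is normal in $N_\Gamma(D)$. By (B1) it equals $D$. The second equality now follows from \eqref{eq:hull-order}.

Put $C=C_\Gamma(D)$, and let $C_{\ell'}$ be its set of $\ell$-regular elements. For a generic $u\in D$ with section $S(u)$, define
\[
\mu_u=\frac1{|\Gamma|}\sum_{\gamma\in S(u)}|\chi(\gamma)|^2=\frac1{|C|}\sum_{y\in C_{\ell'}}|\chi(uy)|^2.
\]
This number is positive by (B5).

We claim that $c(\chi)_\ell\,\mu_u$ is an algebraic integer. The first expression for $\mu_u$ gives $c(\chi)\mu_u=\sum_K\omega_\chi(K)\ol{\chi(K)}$, where $K$ runs over the conjugacy classes in $S(u)$ and $\omega_\chi$ is the central character. So $c(\chi)\mu_u$ is integral. Next, $|C|_\ell$ times the indicator function of $C_{\ell'}$ is a virtual character of $C$, by Brauer's characterization of characters. Since $u$ is central in $C$, the function $y\mapsto|\chi(uy)|^2$ on $C$ is a combination of characters with algebraic integer coefficients. So the second expression shows that $|C|_\ell\,\mu_u$ is integral. The claim follows on taking the greatest common divisor of $c(\chi)$ and $|C|_\ell$.

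For $j$ prime to $|\Gamma|$, the Galois automorphism raising $|\Gamma|$th roots of unity to the $j$th power sends $\mu_u$ to $\mu_{u^j}$. Hence the product of the numbers $c(\chi)_\ell\,\mu_u$ over all generic $u$ is a positive integer. Their arithmetic mean is therefore at least $1$. By Lemma~\ref{lem:generic},
\[
\frac{|D|}2\le c(\chi)_\ell\sum_{u\text{ generic}}\mu_u\le c(\chi)_\ell\cdot d!,
\]
because each section occurs at most $d!$ times in the sum and $\chi$ has norm $1$. By (B1), the ratio $|D|/c(\chi)_\ell$ is a power of $\ell$. It is at most $2\cdot d!<\ell$, so it equals $1$.
\end{proof}

\subsection{Independence of \texorpdfstring{$\ell$}{l}}

\begin{lemma}\label{lem:independence}
Let $\ell_1\ne\ell_2$ be large primes dividing $\Phi_e(q)$, where $e\le d$. Let $D_i$ be a defect group of the $\ell_i$-block of $\chi\in\Irr\Gamma$. Then $r_e(D_1)=r_e(D_2)$.
\end{lemma}

\begin{proof}
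By symmetry it is enough to show that $r_e(D_1)\le r_e(D_2)$. Let $V$ be the Sylow $\ell_2$-subgroup of $Z_{D_1}(\F_q)$. By \eqref{eq:hull-order}, it has order $\Phi_e(q)_{\ell_2}^{\,r_e(D_1)}$. In view of Lemma~\ref{lem:defect}, it suffices to show that $V$ lies in a conjugate of $D_2$.

Choose a generic $u\in D_1$, and put $C=C_\Gamma(u)=C_\Gamma(D_1)$. Then $V$ is a central subgroup of $C$ of order prime to $\ell_1$. By (B5), there is an $\ell_1$-regular $y\in C$ with $\chi(uy)\ne0$. Consider the nonzero function
\[
\phi\colon V\to\CC,\qquad\phi(v)=\chi(uvy).
\]
By (B2) and Lemma~\ref{lem:generic}, at most $d!$ of the $\ell_1$-blocks of $C$ induce to the block of $\chi$. The group $V$ acts by a single linear character on all the simple modules in one such block. So (B3) shows that $\phi$ is a combination of at most $d!$ linear characters of $V$. By the uncertainty principle $|\operatorname{supp}\phi|\cdot|\operatorname{supp}\widehat\phi|\ge|V|$, the function $\phi$ is nonzero at no fewer than $|V|/d!$ points.

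Put $y_2=y_{\ell_2}$ and $A=\langle V,y_2\rangle$, an abelian $\ell_2$-group. Let $\xi\ne\xi'$ be characters of $A$ occurring in $\ol\F_q^{\,d}$. The set of $v\in V$ with $\xi(vy_2)=\xi'(vy_2)$ is empty if $\xi$ and $\xi'$ agree on $V$. Otherwise it is empty or a coset of a proper subgroup. Hence $vy_2$ is generic in $A$ for all but at most $d^2|V|/\ell_2<|V|/d!$ elements $v$.

We may therefore choose $v$ such that $\chi(uvy)\ne0$ and $vy_2$ is generic in $A$. The $\ell_2$-part of $uvy$ is $vy_2$. By (B4), after conjugating $D_2$ we have $vy_2\in D_2$. Then
\[
V\subset Z_A(\F_q)=Z_{\{vy_2\}}(\F_q)\subset Z_{D_2}(\F_q).
\]
By Lemma~\ref{lem:defect}, the Sylow $\ell_2$-subgroup of the last group is $D_2$. So $V\subset D_2$.
\end{proof}

\begin{prop}\label{prop:large-primes}
For every $\chi\in\Irr\Gamma$ there are integers $0\le r_e\le d$ such that the rational number
\[
c(\chi)\Big/\prod_{e=1}^d\Phi_e(q)^{r_e}
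\]
is a unit at every large prime.
\end{prop}

\begin{proof}
If some large prime $\ell$ divides $\Phi_e(q)$, put $r_e=r_e(D)$, where $D$ is a defect group of the $\ell$-block of $\chi$. Otherwise put $r_e=0$. Now apply Lemmas~\ref{lem:defect} and~\ref{lem:independence}.
\end{proof}

\section{Calculation of character degrees}\label{sec:degrees}

We now prove Theorem~\ref{thm:intro-degrees}. Let $\cF_d$ be the finite set of polynomials
\[
\kappa\,x^a\prod_{e=1}^d\Phi_e(x)^{2r_e},\qquad 1\le\kappa\le B,\quad0\le a\le d^2,\quad0\le r_e\le d,
\]
where $\kappa,a,r_e$ are integers. Throughout this section, $G$ has complexity at most $d$ over $\F_q$.

\subsection{Base change and limit measures}\label{ssec:base-change}

\begin{lemma}\label{lem:base-change}
There are a progression $\cM=1+M\Z_{\ge0}$ and a finite set $\Sigma\subset\Q_{>0}$ with the following property. For every $m\in\cM$ and $\chi\in\Irr\Gamma_m$, there are integers $0\le r_e\le d$ such that
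\[
\lambda(\chi)\in\Sigma\,p^{\Z}\cdot\prod_{e=1}^d\Phi_e(q^m)^{2r_e}.
\]
\end{lemma}

\begin{proof}
Only finitely many primes $\ell\ne p$ fail to be large. Choose $K$ greater than $v_\ell(\Phi_e(q))$ for all these $\ell$ and all $e\le d$. Choose $M$ such that $q^M\equiv1\pmod{\ell^K}$ for all these $\ell$. Then $v_\ell(\Phi_e(q^m))$ and $v_\ell(|\GL_d(\F_{q^m})|)$ are constant on $\cM$. In particular, $v_\ell(c(\chi))$ is bounded. Proposition~\ref{prop:large-primes}, applied over $\F_{q^m}$, handles the large primes.
\end{proof}

The set $\Sigma$ depends on $q$. The next lemma is what removes this dependence.

\begin{lemma}\label{lem:measure}
Let $\Sigma\subset\Q_{>0}$ be finite, and let $\nu$ be a finite positive measure on $[0,B]$ supported in $\{0\}\cup\Sigma p^\Z$. If $\int y^j\,d\nu\in\Z$ for all $j\ge0$, then $\nu$ is supported in $\Z$.
\end{lemma}

\begin{proof}
Choose a nonzero $F\in\Z[y]$ whose roots are exactly the finitely many points of $\Sigma p^\Z\cap[1,B]$. The integers $\int F^2y^j\,d\nu$ tend to $0$ by dominated convergence, so they vanish for large $j$. Hence $\nu$ gives mass $0$ to $(0,1)$, and its support is a finite set of rational numbers.

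Let $\kappa$ be one of them. Choose $F_\kappa\in\Z[y]$ which vanishes at the others but not at $\kappa$. Then $\nu(\{\kappa\})F_\kappa(\kappa)\kappa^j$ is an integer for all $j$, so $\kappa\in\Z$.
\end{proof}

\subsection{The main calculation}

\begin{prop}\label{prop:main}
For every $\chi\in\Irr G(\F_q)$ there is some $f\in\cF_d$ with $\lambda(\chi)=f(q)$.
\end{prop}

\begin{proof}
Put
\[
P(x,T)=\prod_{f\in\cF_d}(T-f(x)),\qquad A_g=\av{P^2T^g}.
\]
Call $\chi\in\Irr\Gamma_m$ \emph{exceptional} if $P(q^m,\lambda(\chi))\ne0$. Only exceptional characters contribute to $A_g(m)$, and they contribute positively. Let $\cM$ and $\Sigma$ be as in Lemma~\ref{lem:base-change}. Suppose that $\Gamma_1$ has an exceptional character. Since $1\in\cM$, none of the $A_g$ vanishes identically on $\cM$.

\emph{Step 1. Growth rates.} By Lemma~\ref{lem:regular}, $A_g$ has growth rate $q^{k_g}$ on $\cM$ for some $k_g\in\Z$. The Cauchy--Schwarz inequality gives $A_g^2\le A_{g-1}A_{g+1}$, so the differences $k_{g+1}-k_g$ are nondecreasing. They are bounded above because $\lambda(\chi)\le q^{2md^2}$. Hence there are integers $s$ and $g_0$ such that
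\[
k_{g_0+j}=k_{g_0}+sj\qquad(j\ge0).
\]
For $\chi\in\Irr\Gamma_m$, put $y_\chi=\lambda(\chi)q^{-ms}$.

\emph{Step 2. An upper bound.} Let $m\in\cM$, and let $\chi\in\Irr\Gamma_m$ be exceptional. Then $P(q^m,\lambda(\chi))$ is a nonzero integer. By Lemmas~\ref{lem:leading}(1) and~\ref{lem:norm},
\[
\frac{\lambda(\chi)^g}{|\Gamma_m|}\le A_g(m)\le C_{P^2}\,B^g\,q^{mk_g}.
\]
Take $g$th roots and let $g\to\infty$, keeping $m$ fixed. We obtain $y_\chi\le B$.

\emph{Step 3. The limit measure.} For $m\in\cM$, define
\[
\nu_m=q^{-mk_{g_0}}\sum_{\chi\in\Irr\Gamma_m}\frac{\chi(1)^2}{|\Gamma_m|}\,P(q^m,\lambda(\chi))^2\,\lambda(\chi)^{g_0}\,\delta_{y_\chi}.
\]
By Step 2 this is a positive measure on $[0,B]$. Its moments are
\[
\int y^j\,d\nu_m=A_{g_0+j}(m)\,q^{-mk_{g_0+j}}.
\]
By Lemma~\ref{lem:leading}(2), each moment has a mean on $\cM$, and that mean is a positive integer. Polynomials are dense in the continuous functions on $[0,B]$. So the averages of the $\nu_m$ over initial segments of $\cM$ converge weakly to a measure $\nu$, \emph{all of whose moments are positive integers}. Note that if $U$ is open and $\nu_m(U)=0$ for all large $m$, then $\nu(U)=0$.

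\emph{Step 4. The support of $\nu$.} Let $m\in\cM$ and $\chi\in\Irr\Gamma_m$. Choose the $r_e$ as in Lemma~\ref{lem:base-change}, and put $a=s-2\sum_er_e\deg\Phi_e$. Then
\begin{equation}\label{eq:kappa}
\lambda(\chi)=\kappa_\chi\,q^{ma}\prod_{e=1}^d\Phi_e(q^m)^{2r_e}\qquad\text{with }\kappa_\chi\in\Sigma p^\Z.
\end{equation}
The ratio $y_\chi/\kappa_\chi$ tends to $1$ as $m\to\infty$, uniformly in $\chi$. Moreover, $\Sigma p^\Z$ is closed and discrete in $(0,\infty)$. Therefore each $y_0>0$ has an open neighborhood $U$ such that, for all large $m$,
\[
y_\chi\in U\quad\Longrightarrow\quad\kappa_\chi=y_0.
\]
If $y_0\notin\Sigma p^\Z$, it follows that $\nu(U)=0$. Thus $\nu$ is supported in $\{0\}\cup\Sigma p^\Z$. By Lemma~\ref{lem:measure}, it is supported in $\{0,1,\dots,B\}$.

\emph{Step 5. Conclusion.} Let $y_0\in\{1,\dots,B\}$, and let $U$ be as above. Suppose that $m$ is large and $y_\chi\in U$. By \eqref{eq:kappa},
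\[
v_p(\lambda(\chi))=v_p(y_0)+ma\,v_p(q).
\]
The left side lies between $0$ and $md^2v_p(q)$, because $c(\chi)$ divides $|\GL_d(\F_{q^m})|$. Once $m>\log_2B$, this forces $0\le a\le d^2$. So \eqref{eq:kappa} exhibits $\lambda(\chi)$ as $f(q^m)$ with $f\in\cF_d$, and $\chi$ is not exceptional. Hence $\nu(U)=0$.

We have shown that $\nu$ is concentrated at $0$. This contradicts the positivity of its first moment.
\end{proof}

\subsection{Large characteristic and the order polynomial}

Let $\cF_d^\square$ be the set of those $f\in\cF_d$ which are squares in $\Z[x]$.

\begin{prop}\label{prop:large-char}
There is an integer $p_0$, depending only on $d$, such that for $p>p_0$ the polynomial $f$ in Proposition~\ref{prop:main} can be taken in $\cF_d^\square$.
\end{prop}

\begin{proof}
Put $P_\square=\prod_{f\in\cF_d^\square}(T-f(x))$. We must show that $\av{P_\square^2}(1)=0$. This holds if $q=p>B$. Indeed, in that case $p\nmid\kappa$, so $f(p)$ is a square only when $a$ is even and $\kappa$ is a square.

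For the general case we put all the groups into one family. Let $S$ be the affine space over $\Z[1/2]$ parametrizing $r$-tuples of polynomials of degree at most $d$ on $d\times d$ matrices, where $r$ is the dimension of the space of such polynomials. By Chevalley's theorem, the locus $S'\subset S$ over which the geometric zero set in $\GL_d$ is a subgroup is constructible. A point $z\in S'(\F_q)$ defines a group $G_z$, and every group of complexity at most $d$ in odd characteristic arises in this way. Let $\theta(z)$ be the number $\av{P_\square^2}(1)$ for $G_z$.

By \eqref{eq:moment}, $\theta$ is a $\Z$-linear combination of the point counts of the fibers of finitely many $S$-schemes of finite type. So it is the trace function of a virtual constructible $\Q_2$-sheaf. Partition $S'$ into finitely many normal integral locally closed subschemes $S_i$ on which the sheaves involved are lisse. On $S_i$, the function $\theta$ is obtained by evaluating a continuous class function on $\pi_1(S_i)$ at Frobenius elements.

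Suppose that $S_i$ dominates $\Spec\Z$. Its closed points whose residue field is a prime field of characteristic greater than $B$ have density $1$. By the Chebotarev density theorem for arithmetic schemes \cite[Chapter 9]{Ser12}, their Frobenius classes are dense in $\pi_1(S_i)$. The first paragraph shows that $\theta$ vanishes at these points, so it vanishes on $S_i$. The remaining $S_i$ lie over finitely many primes, and we take $p_0\ge2$ to bound those primes.
\end{proof}

\begin{thm}\label{thm:degrees}
For every $\chi\in\Irr G(\F_q)$ there is some $f\in\cF_d$, dividing $P_G^2$ in $\Q[x]$, such that $\lambda(\chi)=f(q)$. If $p>p_0$, then $f$ can be taken in $\cF_d^\square$.
\end{thm}

\begin{proof}
Let $\cF$ be $\cF_d^\square$ if $p>p_0$, and $\cF_d$ otherwise. Let $\cF'$ consist of the members of $\cF$ which divide $P_G^2$. Choose a progression $\cM=1+M\Z_{\ge0}$ on which $|\Gamma_m|=|\pi_0(G)(\F_q)|\,P_G(q^m)$. If $f\in\cF\smallsetminus\cF'$, then division with remainder shows that $f(q^m)$ does not divide $|\Gamma_m|^2$ for large $m\in\cM$.

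Put $P'=\prod_{f\in\cF'}(T-f(x))$. Propositions~\ref{prop:main} and~\ref{prop:large-char}, applied over $\F_{q^m}$, now give $\av{P'^2}(m)=0$ for all large $m\in\cM$. By Lemma~\ref{lem:power-sum}, the same holds for $m=1$.
\end{proof}

\section{Multiplicities and applications}\label{sec:mult}

Once the possible values of $\lambda$ are known, their multiplicities can be recovered from finitely many moments. We use this to prove Theorem~\ref{thm:intro-mult}, and then we deduce Corollary~\ref{cor:intro}.

\subsection{The Lefschetz formula}

\begin{thm}\label{thm:multiplicities}
Let $G$ have complexity at most $d$ over $\F_q$. There are functions $N_f\colon\Z_{\ge1}\to\Z_{\ge0}$ of Lefschetz type, indexed by $f\in\cF_d$, such that for all $n\ge1$ and all $\lambda_0>0$,
\[
\#\{\chi\in\Irr\Gamma_n:\lambda(\chi)=\lambda_0\}=\sum_{f(q^n)=\lambda_0}N_f(n).
\]
\end{thm}

\begin{proof}
For large $n$ the numbers $f(q^n)$ are distinct. For such $n$, let $N_f(n)$ be the number of $\chi\in\Irr\Gamma_n$ with $\lambda(\chi)=f(q^n)$. Proposition~\ref{prop:main} gives
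\begin{equation}\label{eq:interpolation}
\Bigl\langle T\prod_{f'\ne f}(T-f')\Bigr\rangle(n)=|\Gamma_n|\,N_f(n)\prod_{f'\ne f}\bigl(f(q^n)-f'(q^n)\bigr).
\end{equation}
By Lang's theorem,
\[
\frac{|\GL_d(\F_{q^n})|}{|\Gamma_n|}=\frac{|(\GL_d/G^\circ)(\F_{q^n})|}{|\pi_0(G)(\F_{q^n})|}.
\]
The denominator on the right depends only on $\gcd(n,h)$ for some $h$. Its reciprocal is therefore a rational combination of the functions $\sum_{\zeta^{h'}=1}\zeta^n$ with $h'\mid h$. So the displayed ratio is of Lefschetz type. Multiplying \eqref{eq:interpolation} by it, we find a nonzero $\Pi\in\Z[x]$ such that $N_f(n)\Pi(q^n)$ agrees for large $n$ with a function of Lefschetz type. By Lemma~\ref{lem:division}, the same is true of $N_f$. We use the resulting formula to define $N_f(n)\in\Q$ for all $n\ge1$.

For each $j\ge0$, the identity
\[
\av{T^{j+1}}(n)=|\Gamma_n|\sum_fN_f(n)f(q^n)^j
\]
holds for large $n$. Both sides are of Lefschetz type, so it holds for all $n$. The left side equals $|\Gamma_n|\sum_\chi\lambda(\chi)^j$. Letting $j$ vary gives the formula in the theorem.

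It remains to show that $N_f(n)\in\Z_{\ge0}$ for small $n$ as well. Fix $n$, and let $\ell$ be a sufficiently large prime. By Lemma~\ref{lem:congruence}, we have $|\Gamma_{n\ell}|\equiv|\Gamma_n|\not\equiv0\pmod\ell$. So $\Gal(\F_{q^{n\ell}}/\F_{q^n})$ acts coprimely on $\Gamma_{n\ell}$, with fixed subgroup $\Gamma_n$. By the Glauberman correspondence \cite{Gla68}, it fixes exactly $|\Irr\Gamma_n|$ irreducible characters. It preserves degrees, and its other orbits have size $\ell$. Thus $N_f(n\ell)$ is congruent modulo $\ell$ to an integer between $0$ and $|\Irr\Gamma_n|$. By Lemma~\ref{lem:congruence}, so is $N_f(n)$. Since this holds for infinitely many $\ell$, the rational number $N_f(n)$ equals one of these integers.
\end{proof}

\subsection{Applications}\label{ssec:applications}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
By Proposition~\ref{prop:main}, there are at most $|\cF_d|$ degrees. This is (1).

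For (2), the Greenberg transform \cite{Grb61} of $\cG$ is an affine group scheme of finite type over $\F_q$ whose group of $\F_{q^n}$-points is $\cG(\mathfrak o_n/\varpi^r)$. Apply Theorem~\ref{thm:multiplicities} to its reduced subgroup.

For (3), spread $H$ out to a closed subgroup scheme $\mathcal H$ of a general linear group over a finitely generated ring $R\subset\CC$. The reduced fibers of $\mathcal H$ over finite fields have complexity at most some $d$. We may assume that all primes up to $p_0$ are invertible in $R$. Write
\[
\prod_{f\in\cF_d^\square}(T-f(x))=\sum_jb_j(x)T^j,
\]
and put $\mathcal X_g=\Hom(\pi_g,\mathcal H)$. By Proposition~\ref{prop:large-char} and \eqref{eq:moment}, for every homomorphism $R\to\F_q$ and every $g\ge0$ we have
\[
\sum_jb_j(q)\,|\mathcal X_{g+j}(\F_q)|=0.
\]
Katz \cite[Appendix, Theorem 6.1.2]{HRV08} proved that if an integral combination of separated $R$-schemes of finite type has point count zero for every homomorphism from $R$ to a finite field, then its $E$-polynomial is zero. Since $E(\A^1)=uv$, we obtain
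\[
\sum_jb_j(uv)\,E(\Hom(\pi_{g+j},H);u,v)=0\qquad(g\ge0).
\]
The characteristic roots of this recurrence are the distinct elements $f(uv)\in\Q(u,v)$, and (3) follows.
\end{proof}

\end{document}
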